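\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dlin}{d^{\mathrm{lin}}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Bad}{Bad}
\setlist[enumerate]{label=(\roman*)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
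\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Linear graph codes beyond the logarithmic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of graphs on $n$ labeled vertices is a linear graph code if it is closed under symmetric difference. We prove that if such a code contains no copy of a fixed graph $H$ with an even number of edges, then its density is at most $\exp(-\exp(c(\log\log n)^{1/3}))$ for large $n$, where $c>0$ is absolute. This saves more than any power of $\log n$; the best previous bound was $O(1/\log n)$. The proof rests on a new Ramsey-type estimate, which also shows that the Erd\H{o}s--Gy\'arf\'as function $f(n,p,q)$ is polylogarithmically bounded in $n$ only when $q\leq\lceil\log_2p\rceil$. The case of $f(n,4,3)$ solves a problem of Conlon, Fox and Sudakov.
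\end{abstract}

\maketitle

\section{Introduction}

Identify each graph on $[n]$ with the indicator vector of its edge set, so that the graphs form a vector space $\F_2^{K_n}$ in which addition is symmetric difference. A \emph{linear graph code} is a subspace $\calC$ of this space. Graph codes were studied by Alon, Gujgiczer, K\"orner, Milojevi\'c and Simonyi \cite{AGKMS} and by Alon \cite{Alon}, who asked how large a code can be if it avoids a fixed graph $H$. For linear codes, the quantity in question is
\[
\dlin_H(n)=2^{-\binom n2}\max\{|\calC| : \calC\leq \F_2^{K_n}\text{ and no member of $\calC$ is a copy of $H$}\},
\]
where a copy of $H$ is padded with isolated vertices. If $H$ has an odd number of edges, then the graphs with an even number of edges form such a code of density $1/2$. We therefore consider only graphs $H$ with an even number of edges.

The problem is essentially one about edge colorings. A copy of $H$ in an edge-colored $K_n$ is \emph{even-chromatic} if it uses every color an even number of times, and $r_H(n)$ denotes the least number of colors with which such copies can be avoided. Coloring each edge by its coset modulo $\calC$ shows that
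\begin{equation}\label{eq:code-color}
\dlin_H(n)\leq 1/r_H(n).
\end{equation}
Conversely, BCH codes give $\dlin_H(n)\geq r_H(n)^{-O_H(1)}$ \cite{Alon,Versteegen}.

Alon deduced from Ramsey's theorem that $r_H(n)=\Omega(\log n/\log\log n)$.\footnote{Logarithms without a subscript are natural.} Building on a theorem of Fox and Sudakov \cite{FS} about $K_4$, Versteegen \cite{Versteegen} improved this as follows.

\begin{theorem}[Versteegen]\label{thm:old}
There is $c>0$ such that every graph $H$ with an even number of edges satisfies $r_H(n)\geq c\log n$ and $\dlin_H(n)\leq 1/(c\log n)$ once $n$ is large enough.
\end{theorem}

Versteegen also showed that $r_H(n)$ grows polynomially for almost all $H$, and Janzer and Yip \cite{JY} sharpened his estimate for the proportion of exceptions. Cliques are among the exceptions. We have $r_{K_4}(n)\leq\exp(O(\sqrt{\log n}))$ by \cite{Versteegen}, which simplifies a coloring of Cameron and Heath \cite{CH}. Following work on small cliques \cite{BHZ,GXZ,LYY,Yip}, Zhang \cite{Zhang} recently proved that $r_{K_p}(n)=n^{o(1)}$ for every $p\geq 4$. As far as we know, Theorem~\ref{thm:old} has remained the best lower bound for general $H$, and also for $H=K_4$ (see the discussion in \cite{Zhang}). Our main result replaces the logarithm by a much larger function.

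\begin{theorem}\label{thm:main}
There is $c>0$ such that for every graph $H$ with an even number of edges and every $n\geq n_0(H)$,
\[
r_H(n)\geq\exp\bigl(\exp\bigl(c(\log\log n)^{1/3}\bigr)\bigr)
\quad\text{and}\quad
\dlin_H(n)\leq\exp\bigl(-\exp\bigl(c(\log\log n)^{1/3}\bigr)\bigr).
\]
\end{theorem}

For every fixed $A$, this bound on $r_H(n)$ eventually exceeds $(\log n)^A$, and even $\exp((\log\log n)^A)$.

We obtain Theorem~\ref{thm:main} by finding a more rigid pattern. A \emph{$d$-cube} in an edge-colored complete graph is a family of distinct vertices $x_a$, $a\in\{0,1\}^d$, for which there are colors $c_1,\dots,c_d$ such that $x_ax_b$ has color $c_i$ whenever $a$ and $b$ first differ in position $i$. These colors need not be distinct, and we call $(c_1,\dots,c_d)$ the \emph{signature} of the cube. A $2$-cube is thus a $K_4$ made up of a monochromatic $C_4$ and a monochromatic perfect matching. Let $R_d(k)$ be the least $n$ such that every edge coloring of $K_n$ with $k$ colors contains a $d$-cube. The theorem of Fox and Sudakov behind Theorem~\ref{thm:old} states that $R_2(k)\leq2^{O(k)}$. We prove a bound of the form $\exp(k^{o(1)})$ for every $d$.

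\begin{theorem}\label{thm:cube}
For every $d\geq1$ there is $C_d>0$ such that for all $k\geq3$,
\[
R_d(k)\leq\exp\bigl(\exp\bigl(C_d(\log\log k)^3\bigr)\bigr).
\]
\end{theorem}

This has a consequence for the function $f(n,p,q)$ of Erd\H{o}s and Gy\'arf\'as \cite{EG}, the least number of colors in an edge coloring of $K_n$ in which every $K_p$ receives at least $q$ colors. Mubayi \cite{Mubayi} proved that $f(n,4,3)\leq\exp(O(\sqrt{\log n}))$. Improving on Kostochka and Mubayi \cite{KM}, Fox and Sudakov \cite{FS} proved that $f(n,4,3)=\Omega(\log n)$. Conlon, Fox and Sudakov \cite[Problem~3.25]{CFS} asked for a proof that $f(n,4,3)=\omega(\log n)$. The next corollary provides one, and it identifies all pairs $(p,q)$ for which polylogarithmically many colors suffice. Its first assertion is well known.

\begin{corollary}\label{cor:EG}
Let $p\geq3$ and $1\leq q\leq\binom p2$. If $q\leq\lceil\log_2p\rceil$, then $f(n,p,q)\leq\lceil\log_2n\rceil$. Otherwise, there is $c_p>0$ such that $f(n,p,q)\geq\exp(\exp(c_p(\log\log n)^{1/3}))$ for all large $n$.
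\end{corollary}

Theorem~\ref{thm:cube} is proved by an increment argument. In Section~\ref{sec:gain}, we set up the argument and gain a constant factor. In Section~\ref{sec:square}, which contains the main new step, we show how to square a given gain at a small cost. The three results above are deduced in Section~\ref{sec:general}, and Section~\ref{sec:remarks} discusses what remains open.

\section{A constant gain}\label{sec:gain}

In this section and the next, we fix $d\geq1$, $k\geq3$, and an edge coloring $\chi$ of the complete graph on a finite set $V$ that uses colors from $[k]$ and has no $(d+1)$-cube. We put
\[
h=2^d,\qquad m=2h,\qquad \omega=(k+1)^{-m^2}.
\]
Implicit constants may depend on $d$ and on the parameters called $\e$ and $\e_0$, but on nothing else.

A \emph{measure} $M$ on a finite set is a non-negative function, and $|M|$ is its total mass. Inequalities between measures are pointwise. If $\rho$ is a measure on $V$, then $\rho^j$ is the product measure on $V^j$. If $\rho$ is a probability measure, then $\rho_X$ is $\rho$ conditioned on $X$. For measures $M,N$ on $V^m$, let
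\[
\Delta(M,N)=\max_{F\subset V}\bigl(M(F^m)-N(F^m)\bigr).
\]
This is non-negative, as $F$ may be empty. We write $M\preceq N$ if $\Delta(M,N)=0$.

A \emph{test} is a function $\kappa\colon V^m\to[0,1]$ of the form $\kappa(a)=\Prob(a\in F^m)$ for some random set $F\subset V$. We write $\langle\kappa,M\rangle=\sum_a\kappa(a)M(a)$. By the minimax theorem, for every $M$ and every non-empty compact convex set $\calB$ of measures on $V^m$, there is a test $\kappa$ such that
\begin{equation}\label{eq:minimax}
\langle\kappa,M-B\rangle\geq\min_{B'\in\calB}\Delta(M,B')\qquad\text{for all }B\in\calB.
\end{equation}

Give the loops a new color by setting $\chi(xx)=0$. We say that $a,b\in V^m$ are \emph{joined} if $\chi(a_ib_j)$ is the same for all $i,j\in[m]$, and we define the symmetric bilinear form
\[
\Phi(M,N)=\frac1{k+1}\sum_{a,b\text{ joined}}M(a)N(b).
\]

\begin{lemma}\label{lem:form}
Let $M,M',N$ be measures on $V^m$ and let $\mu,\nu$ be probability measures on $V$.
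\begin{enumerate}
\item $\Phi(M,N)\leq\Phi(M',N)+\Delta(M,M')|N|$.
\item $\Phi(\mu^m,\nu^m)\geq\omega$.
\item Suppose that the first $h$ entries of each tuple in the support of $M$ or $N$ are, in some order, the vertices of a $d$-cube, and that all these cubes have the same signature. Then $\Phi(M,N)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_{c,b}=\{x:\chi(xb_j)=c\text{ for all }j\in[m]\}$. Then
\[
\Phi(M,N)=\frac1{k+1}\sum_{c=0}^k\sum_{b\in V^m}N(b)M(F_{c,b}^m),
\]
which gives (i). Let $p_c$ be the probability that $\chi(xy)=c$ for independent $x\sim\mu$ and $y\sim\nu$. Two applications of Jensen's inequality give $\sum_b\nu^m(b)\mu(F_{c,b})^m\geq p_c^{m^2}$, and a third gives (ii).

For (iii), suppose that tuples $a$ and $b$ from the two supports are joined. Since $a_1\neq a_2$, the color joining them is not $0$. The two cubes are therefore disjoint, and together they form a $(d+1)$-cube, a contradiction.
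\end{proof}

It is possible to increase $\Phi$ by a constant factor when both of its arguments are rich in cubes of the same signature. However, the two arguments need not have any signature in common afterwards, so this step cannot simply be repeated. We therefore record increments in a form in which the two sides act separately and share only a short label. Call a probability measure $\rho$ on $V$ \emph{$D$-flat} if $\rho(x)\leq e^{-D}$ for all $x$.

\begin{definition}\label{def:scheme}
A \emph{$(\theta,\ell,D)$-scheme} consists of a set $T$ of at most $e^\ell$ labels, a finite set $I$, a symmetric matrix $(\gamma_{ii'})_{i,i'\in I}$ of non-negative numbers with sum at most $\theta$, and, for every $D$-flat $\rho$,
\begin{itemize}
\item a label $\lab(\rho)\in T$,
\item a probability measure $\mu(\rho)$ whose support lies in that of $\rho$, and
\item measures $M_i(\rho)$ on $V^m$ with $|M_i(\rho)|\leq1$ and $M_i(\rho)\leq e^D\rho^m$, for $i\in I$.
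\end{itemize}
We require that whenever $\lab(\rho)=\lab(\rho')$,
\begin{equation}\label{eq:scheme}
\Phi\bigl(\mu(\rho)^m,\mu(\rho')^m\bigr)\leq\sum_{i,i'\in I}\gamma_{ii'}\,\Phi\bigl(M_i(\rho),M_{i'}(\rho')\bigr).
\end{equation}
\end{definition}

A scheme remains a scheme if its parameters are increased. We think of $1/\theta$ as its gain.

\begin{lemma}\label{lem:end}
If there is a $(\theta,\ell,D)$-scheme with $\theta<\omega$, then $|V|<e^D$.
\end{lemma}

\begin{proof}
Otherwise the uniform measure is $D$-flat, and we may use it for both $\rho$ and $\rho'$ in \eqref{eq:scheme}. The left side is at least $\omega$ by Lemma~\ref{lem:form}(ii), while the right side is at most $\theta$.
\end{proof}

\begin{proposition}\label{prop:base}
There is a $(\theta_0,d\log k,D_0)$-scheme, where $\theta_0<1$ depends only on $d$ and $D_0=O(\log k\cdot\log(kR_d(k)))$.
\end{proposition}

The proposition rests on the following lemma. Its proof adapts the positivity argument for high moments of Kelley and Meka \cite{KelleyMeka}. Versions of that argument for matrices and graphs appear in \cite{KLM,FHHK}.

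\begin{lemma}\label{lem:unbalance}
Let $0<\alpha,\eta,\e\leq1/2$ and $\beta=5^{-h}$. There is $D=O(\log(1/\alpha)\log(1/\eta))$ with $e^D\geq\alpha^{-m}$ such that the following holds. Let $\rho$ be a probability measure on $V$, and let $A\leq\alpha^{-1}\rho^h$ be a probability measure on $V^h$ all of whose one-dimensional marginals equal $\mu$. Then there is a probability measure $M\leq e^D\rho^m$ with
\[
\Delta\bigl(\mu^m,\ \beta A\otimes\mu^h+(1-\beta+\e)M\bigr)\leq\eta.
\]
\end{lemma}

\begin{proof}
Choose an even integer $t=O(\log(1/\alpha))$ with $(2/\alpha)^{1/t}\leq1+\e$ and $4\eta^{t-1}\leq\e\alpha$, and define $D$ by $e^D=\alpha^{-m}\eta^{-t}$. Let $\calM$ be the set of probability measures $M\leq e^D\rho^m$. It contains $\mu^m$, because $\mu\leq\rho/\alpha$.

Fix a test $\kappa$ with random set $F$, and let $\Gamma=\max_{M\in\calM}\langle\kappa,M\rangle$. For $0\leq j\leq m$ and $a\in V^j$, put
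\[
\kappa_j(a)=\E\bigl[1_{F^j}(a)\,\mu(F)^{m-j}\bigr].
\]
For $j\in[h]$, let $y_j=\E_{a\sim A}\,\kappa_j(a_1,\dots,a_j)$. Then $y_1=\kappa_0=\langle\kappa,\mu^m\rangle\leq\Gamma$ and $y_h=\langle\kappa,A\otimes\mu^h\rangle$. By \eqref{eq:minimax}, it suffices to show that
\begin{equation}\label{eq:base-goal}
y_1\leq\beta y_h+(1-\beta+\e)\Gamma+\eta.
\end{equation}
We may assume that $\kappa_0>\eta$, and hence that $\Gamma>\eta$.

For every $j\in[m]$, we have
\begin{equation}\label{eq:tail}
\rho^j(\{\kappa_j>\Gamma\})<\eta^t.
\end{equation}
Otherwise, conditioning $\rho^j$ on this set and taking the product with $\mu^{m-j}$ would give $M\in\calM$ with $\langle\kappa,M\rangle>\Gamma$. It follows that $\int\kappa_j^t\,d\rho^j\leq\Gamma^t+\eta^t\leq2\Gamma^t$.

Consider the real functions on those values of $F$ that have positive probability and satisfy $\mu(F)>0$, with the inner product $(u,v)=\E[u(F)v(F)\mu(F)^m]$. For $a\in V^j$, let $u_a(F)=1_{F^j}(a)\mu(F)^{-j}$. If $a\in V^i$, $b\in V^j$ and $i+j<m$, then $(u_a,u_b)=\kappa_{i+j}(a,b)$. In particular, the constant function $1$ has squared norm $\kappa_0$, so the map $\sigma v=2\kappa_0^{-1}(v,1)1-v$ is an isometry.

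Fix $j\in[h-1]$. For $a\in V^j$ and $b\in V$, let
\[
g(a,b)=(u_a,\sigma u_b)=\frac{2\kappa_j(a)\kappa_1(b)}{\kappa_0}-\kappa_{j+1}(a,b).
\]
The Cauchy--Schwarz inequality in the $t$-th tensor power gives
\begin{align*}
\int g^t\,d\rho^{j+1}&=\Bigl(\E_{a\sim\rho^j}\,u_a^{\otimes t},\ \E_{b\sim\rho}\,(\sigma u_b)^{\otimes t}\Bigr)\\
&\leq\Bigl(\int\kappa_{2j}^t\,d\rho^{2j}\Bigr)^{1/2}\Bigl(\int\kappa_2^t\,d\rho^2\Bigr)^{1/2}\leq2\Gamma^t.
\end{align*}
Now let $(a,b)$ consist of the first $j+1$ entries of a sample from $A$. Since $t$ is even and $A\leq\alpha^{-1}\rho^h$, we get $\E g(a,b)\leq(2/\alpha)^{1/t}\Gamma\leq(1+\e)\Gamma$.

If $\kappa_j(a)$ and $\kappa_1(b)$ are both at most $\Gamma$, then
\[
\kappa_j(a)\kappa_1(b)/\kappa_0\geq\kappa_j(a)\kappa_1(b)/\Gamma\geq\kappa_j(a)+\kappa_1(b)-\Gamma.
\]
By \eqref{eq:tail}, the remaining case has probability at most $2\eta^t/\alpha\leq\e\Gamma/2$, and there the inequality fails by at most $2$. Therefore
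\[
y_{j+1}\geq2(y_j+y_1-\Gamma-\e\Gamma)-(1+\e)\Gamma.
\]
With $z=\Gamma-y_1+\e\Gamma$, this implies $\Gamma-y_{j+1}\leq2(\Gamma-y_j)+3z$. By induction, $\Gamma-y_j\leq5^{j-1}z$. Hence $\beta(\Gamma-y_h)\leq z$, which yields \eqref{eq:base-goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $N=R_d(k)$, which is finite by Ramsey's theorem. Put
\[
\alpha=1/(2N^hk^d),\qquad\beta=5^{-h},\qquad\e=\beta^2/10,\qquad\eta=\e\omega/3,
\]
and let $D_0$ be given by Lemma~\ref{lem:unbalance}.

Let $\rho$ be $D_0$-flat. Since $e^{D_0}\geq N^2$, a sequence of $N$ independent samples from $\rho$ has no repetition with probability at least $1/2$, and in that case it contains a $d$-cube. By the union bound, there is a signature whose cubes, viewed as $h$-tuples, have $\rho^h$-measure at least $\alpha$. We take it to be $\lab(\rho)\in[k]^d$.

Condition $\rho^h$ on these cubes and permute the $h$ entries uniformly at random. The resulting measure $A$ satisfies $A\leq\alpha^{-1}\rho^h$ and has equal marginals. Let $\mu(\rho)$ be this marginal, let $M_1(\rho)=A\otimes\mu(\rho)^h$, and let $M_2(\rho)$ be the measure from Lemma~\ref{lem:unbalance}. Both are at most $e^{D_0}\rho^m$.

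Put $\beta_1=\beta$ and $\beta_2=1-\beta+\e$, and suppose that $\lab(\rho)=\lab(\rho')$. Applying Lemma~\ref{lem:form}(i) in each argument, we get
\[
\Phi\bigl(\mu(\rho)^m,\mu(\rho')^m\bigr)\leq\sum_{i,i'\in[2]}\beta_i\beta_{i'}\Phi\bigl(M_i(\rho),M_{i'}(\rho')\bigr)+3\eta.
\]
By Lemma~\ref{lem:form}(iii), the term with $i=i'=1$ vanishes. By Lemma~\ref{lem:form}(ii), $3\eta$ is at most $\e$ times the left side. So \eqref{eq:scheme} holds with $\gamma_{11}=0$ and $\gamma_{ii'}=\beta_i\beta_{i'}/(1-\e)$ otherwise. These numbers sum to $((1+\e)^2-10\e)/(1-\e)<1$.
\end{proof}

\section{Squaring the gain}\label{sec:square}

The aim of this section is the following proposition. It is essential that the last parameter of the new scheme is linear in $D$.

\begin{proposition}\label{prop:square}
For every $\e_0>0$ there is $C_0=C_0(d,\e_0)\geq1$ with the following property. If there is a $(\theta,\ell,D)$-scheme with $\theta\leq1$, $\ell\geq\log k$ and $D\geq1$, then there is a
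\[
\bigl((1+\e_0)\theta^2,\ C_0\ell\log k,\ C_0D\ell^4\bigr)\text{-scheme}.
\]
\end{proposition}

We would like to apply the given scheme twice. The label for the second application has to be announced in advance, but the first application may lead to a place where this label is no longer available. Our remedy is to prepare a long list of labels, most of which remain available after the first application, and to announce $O(\log k)$ random entries from it. Each side can then use most of the announced entries, so the two sides have most of them in common. A simpler synchronization problem of this kind, for colors on the branches of a tree, was studied by Pach, Solymosi and Tardos \cite{PST}.

The list is provided by two lemmas that do not involve the coloring. In both, $0<\e<1/2$, the constant $C=C(\e)$ is sufficiently large, $\ell\geq1$, and $r\geq C$ is an integer. We put
\begin{equation}\label{eq:zeta}
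\zeta=e^{-3r\ell},\qquad\xi=e^{-Cr\ell^2}.
\end{equation}
We are given a probability measure $\rho$ with finite support $\Omega$, a set $T$ with $|T|\leq e^\ell$, and, for each $\tau\in T$, a finitely generated convex cone $\calS_\tau$ of measures on $\Omega$. We assume that
\begin{equation}\label{eq:ubiquity}
\text{every $X\subset\Omega$ with $\rho(X)\geq\xi$ supports a non-zero member of some $\calS_\tau$.}
\end{equation}
Let $\calS_\tau^+$ be the set of measures $\nu$ for which some $\nu'\in\calS_\tau$ satisfies $\nu\leq\nu'$ and $|\nu'|\leq(1+\e)|\nu|$. As a projection of a polyhedral cone, it is a closed convex cone. We write $y_+=\max\{y,0\}$.

The first lemma assigns to each vertex a distribution on labels that remains usable however the vertices are reweighted.

\begin{lemma}\label{lem:stable}
There are a set $U\subset\Omega$ with $\rho(U)\geq\xi$ and functions $p_\tau\colon U\to[0,1]$ with $\sum_\tau p_\tau=1$ such that the following holds. For every $f\colon U\to[0,1]$, there are functions $w_\tau\colon U\to[0,1]$ with $fp_\tau w_\tau\rho_U\in\calS_\tau^+$ for all $\tau$ and
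\begin{equation}\label{eq:stable}
\int f\cdot\Bigl(1-\e-\sum_\tau p_\tau w_\tau\Bigr)_+\,d\rho_U\leq8\zeta.
\end{equation}
\end{lemma}

\begin{proof}
A \emph{packing} of $X\subset\Omega$ is a family $q=(q_\tau)_{\tau\in T}$ of non-negative functions on $\Omega$ with $q_\tau\rho\in\calS_\tau$ and $\sum_\tau q_\tau\leq1_X$. The packings of $X$ form a compact convex set. Let $\phi(y)=y-y\log y$, with $\phi(0)=0$, and define
\[
\Ent(q)=\int\sum_\tau\phi(q_\tau)\,d\rho.
\]
The function $\phi$ is strictly increasing on $[0,1]$. Since $(1+u)\log(1+u)+(1-u)\log(1-u)\geq u^2$ for $|u|\leq1$, it satisfies
\begin{equation}\label{eq:concave}
\phi\Bigl(\frac{y+y'}2\Bigr)-\frac{\phi(y)+\phi(y')}2\geq\frac{(y-y')^2}{4(y+y')},
\end{equation}
where $0/0=0$. For non-empty $X$, let $q^X$ be a packing of $X$ that maximizes $\Ent$, and let $\ent(X)=\Ent(q^X)/\rho(X)$. Then $0\leq\ent(X)\leq1+\log|T|\leq2\ell$.

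\smallskip
\emph{Step 1: the choice of $U$ and $p$.}
Let $\delta=\e^4/128$. Starting from $\Omega$, pass to a subset of relative measure at least $\zeta$ for as long as doing so decreases $\ent$ by more than $\delta$. We end with a set $U_0$ such that $\rho(U_0)\geq\zeta^{2\ell/\delta}\geq4\xi$. Call $X\subset U_0$ \emph{large} if $\rho(X)\geq\zeta\rho(U_0)$, so that $\ent(X)\geq\ent(U_0)-\delta$ for all large $X$. Let $p=q^{U_0}$, and call a large set $X$ \emph{unstable} if
\[
\int_X\sum_\tau|q^X_\tau-p_\tau|\,d\rho>\frac{\e^2}2\rho(X).
\]

Take a maximal family of disjoint unstable sets, and let $Y$ be its union. Let $q$ be the sum of the packings $q^X$, where $X$ ranges over this family and over the set $U_0\setminus Y$ if it is non-empty. Then $q$ is a packing of $U_0$. All the parts except possibly the last are large, and $2\ell\zeta\leq\delta$, so
\[
\Ent(q)\geq\Ent(p)-2\delta\rho(U_0).
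\]
Since $\Ent((p+q)/2)\leq\Ent(p)$, it follows from \eqref{eq:concave} that
\[
\int\sum_\tau\frac{(p_\tau-q_\tau)^2}{p_\tau+q_\tau}\,d\rho\leq4\delta\rho(U_0).
\]
By Cauchy--Schwarz, $\int\sum_\tau|p_\tau-q_\tau|\,d\rho\leq\sqrt{8\delta}\,\rho(U_0)=\e^2\rho(U_0)/4$. Hence $\rho(Y)\leq\rho(U_0)/2$.

The set $Z=\{x\in U_0:\sum_\tau p_\tau(x)<1\}$ supports no non-zero member of any $\calS_\tau$, as we could otherwise use a small multiple of it to increase $\Ent(p)$. By \eqref{eq:ubiquity}, $\rho(Z)<\xi\leq\rho(U_0)/4$. We set $U=U_0\setminus(Y\cup Z)$. Then $\rho(U)\geq\rho(U_0)/4\geq\xi$, we have $\sum_\tau p_\tau=1$ on $U$, and no subset of $U$ is unstable.

\smallskip
\emph{Step 2: an estimate on average.}
For $f\colon U\to[0,1]$, let $\calG(f)$ be the compact convex set of families $g=(g_\tau)$ of functions on $U$ with $0\leq g_\tau\leq fp_\tau$ and $g_\tau\rho_U\in\calS_\tau^+$. We claim that for every $X\subset U$ there is $g^X\in\calG(1_X)$ with
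\begin{equation}\label{eq:average}
\int_X\Bigl(1-\sum_\tau g^X_\tau\Bigr)d\rho_U\leq\frac\e2\rho_U(X)+4\zeta.
\end{equation}
If $X$ is not large, take $g^X=0$. Otherwise, let $n_\tau=\min\{q^X_\tau,p_\tau\}$. Set $g^X_\tau=n_\tau$ if $\int q^X_\tau\,d\rho\leq(1+\e)\int n_\tau\,d\rho$, and set $g^X_\tau=0$ if not. Then $g^X\in\calG(1_X)$. In the second case, $\int n_\tau\,d\rho<\e^{-1}\int(q^X_\tau-n_\tau)\,d\rho$. In both cases, therefore,
\[
\int_X(p_\tau-g^X_\tau)\,d\rho\leq\frac1\e\int_X|q^X_\tau-p_\tau|\,d\rho.
\]
As $X$ is not unstable, summing over $\tau$ proves \eqref{eq:average}.

\smallskip
\emph{Step 3: a pointwise estimate.}
It remains to find, for each $f$, a family $g\in\calG(f)$ with
\begin{equation}\label{eq:pointwise}
\int\Bigl((1-\e)f-\sum_\tau g_\tau\Bigr)_+d\rho_U\leq8\zeta,
\end{equation}
since we can then take $w_\tau=g_\tau/(fp_\tau)$. The functions $f$ for which such a family exists form a convex set, so we may assume that $f=1_X$. By the minimax theorem, it is enough to find, for each $y\colon X\to[0,1]$, a family $g\in\calG(1_X)$ with $\int_Xy\,(1-\e-\sum_\tau g_\tau)\,d\rho_U\leq8\zeta$.

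For $i\geq0$, let $X_i=\{x\in X:2^{-i-1}<y(x)\leq2^{-i}\}$, and take $g=\sum_ig^{X_i}$. By \eqref{eq:average},
\[
\int_Xy\Bigl(1-\sum_\tau g_\tau\Bigr)d\rho_U\leq\sum_{i\geq0}2^{-i}\Bigl(\frac\e2\rho_U(X_i)+4\zeta\Bigr)\leq\e\int_Xy\,d\rho_U+8\zeta.
\]
This proves \eqref{eq:pointwise}.
\end{proof}

Now sample $x\sim\rho_U$ and then, given $x$, a list $W=(W_1,\dots,W_r)$ of independent labels with distribution $(p_\tau(x))_{\tau\in T}$. Let $\pi_W$ be the conditional law of $x$ given $W$. Writing $p_L=\prod_{\tau\in L}p_\tau$ for a list or multiset $L$, we have
\begin{equation}\label{eq:posterior}
\pi_W=p_W\rho_U/\Prob(W).
\end{equation}
Lemma~\ref{lem:stable} shows that a fresh label is likely to be usable for $\pi_W$. The second lemma shows that most labels in $W$ itself are usable too, with an exponentially small error. Its proof uses the symmetrization technique of Vapnik and Chervonenkis \cite{VC}.

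\begin{lemma}\label{lem:list}
For every set $G\subset U$, there are functions $v_{G,W,i}\colon U\to[0,1]$, indexed by the possible lists $W$ and by $i\in[r]$, such that $1_Gv_{G,W,i}\pi_W\in\calS^+_{W_i}$ and such that the sets
\[
\Bad(G,W)=\Bigl\{x\in G:\frac1r\sum_{i=1}^rv_{G,W,i}(x)<1-3\e\Bigr\}
\]
satisfy $\E\,\pi_W(\Bad(G,W))\leq e^{-\e^2r/3}$.
\end{lemma}

\begin{proof}
For each multiset $L$ of $2r-1$ labels, let $w^L_\tau$ be the functions that Lemma~\ref{lem:stable} provides for $f=1_Gp_L$. Given $x$, let $W'$ be an independent copy of $W$, and let $\Lambda$ be the multiset of all $2r$ labels in $W$ and $W'$. We write $\Lambda-\tau$ for $\Lambda$ with one copy of $\tau$ removed. Define
\[
v_{G,W,i}(x)=\sum_{W'\in T^r}p_{W'}(x)\,w^{\Lambda-W_i}_{W_i}(x).
\]
Then
\[
1_Gv_{G,W,i}\,p_W\rho_U=\sum_{W'\in T^r}1_G\,p_{\Lambda-W_i}\,p_{W_i}\,w^{\Lambda-W_i}_{W_i}\rho_U\in\calS^+_{W_i},
\]
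and \eqref{eq:posterior} gives the first assertion.

Consider the random variables
\[
Y=\frac1r\sum_{i=1}^rw^{\Lambda-W_i}_{W_i}(x),\qquad Y'=\frac1r\sum_{i=1}^rw^{\Lambda-W'_i}_{W'_i}(x).
\]
Exchanging $W_i$ and $W'_i$ preserves both the joint distribution and $\Lambda$. It changes the sign of the $i$-th term of $Y'-Y$ and leaves the other terms alone. By Hoeffding's inequality for random signs,
\[
\E(Y'-Y-\e)_+\leq\Prob(Y'-Y>\e)\leq e^{-\e^2r/2}.
\]
Given $x$ and the list $L$ of the $2r-1$ labels other than $W'_i$, the expectation of $w^L_{W'_i}(x)$ is $\sum_\tau p_\tau(x)w^L_\tau(x)$. Thus Jensen's inequality and \eqref{eq:stable} give
\begin{align*}
\E\Bigl[1_G(x)\bigl(1-\e-\E[Y'\mid x,W]\bigr)_+\Bigr]
&\leq\sum_{L\in T^{2r-1}}\int1_Gp_L\Bigl(1-\e-\sum_\tau p_\tau w^L_\tau\Bigr)_+d\rho_U\\
&\leq8\zeta e^{2r\ell}\leq8e^{-r}.
\end{align*}
Combining the two estimates, we obtain
\[
\E\Bigl[1_G(x)\bigl(1-2\e-\E[Y\mid x,W]\bigr)_+\Bigr]\leq e^{-\e^2r/2}+8e^{-r}.
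\]
Finally, $\E[Y\mid x,W]=\frac1r\sum_iv_{G,W,i}(x)$. By Markov's inequality, the event $x\in\Bad(G,W)$ has probability at most $\e^{-1}(e^{-\e^2r/2}+8e^{-r})\leq e^{-\e^2r/3}$.
\end{proof}

In Lemma~\ref{lem:list}, the set $G$ is fixed before $W$ is sampled, whereas the outcome of applying a scheme to $\pi_W$ may depend on $W$ in any way. We bridge this gap by sifting, the form of dependent random choice used in \cite{KelleyMeka,KLM}. It replaces the outcome by a random set $G$ whose law depends on $W$ only mildly.

\begin{proof}[Proof of Proposition~\ref{prop:square}]
We use the notation of Definition~\ref{def:scheme} for the given scheme. Choose $0<\e<1/(8m)$ so small that
\[
\Theta:=\frac{(1+\e)^{2m+2}}{(1-8m\e)(1-\e)}\leq1+\e_0.
\]
Let $\eta=\e\omega/12$, $s=\lceil\e^{-2}\log(m/\eta)\rceil$ and $t=\lceil2D/\e\rceil$. Let $r\geq C$ be the least integer with
\begin{equation}\label{eq:r}
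2m(2/\eta)^t\,e^{(s+1)\ell t}\,e^{-\e^2r/3}\leq\eta.
\end{equation}
Define $\xi$ by \eqref{eq:zeta}, and put $D_1=Cr\ell^2+r\ell+1$ and $D^*=D+mD_1$. Since $\ell\geq\log k$, we have
\[
s=O(\log k),\qquad r=O(D\ell^2),\qquad D^*=O(D\ell^4).
\]
It therefore suffices to construct a $(\Theta\theta^2,(s+1)\ell,D^*)$-scheme. Its labels will be the tuples $\lambda=(\lambda_0,\dots,\lambda_s)\in T^{s+1}$. In the first three steps, we fix a $D^*$-flat measure $\rho$ with support $\Omega$.

\smallskip
\emph{Step 1: a random label.}
If $X\subset\Omega$ and $\rho(X)\geq\xi$, then $\rho_X\leq e^{D_1}\rho$, so $\rho_X$ is $D$-flat. Let $\calX_\tau$ be the family of such sets $X$ with $\lab(\rho_X)=\tau$. Let $\calS_\tau$ be the cone generated by the measures $\mu(\rho_X)$ for $X\in\calX_\tau$, so that \eqref{eq:ubiquity} holds. Let $\calQ_\tau$ be the convex hull of $0$ and the measures $\mu(\rho_X)^m$ for $X\in\calX_\tau$. By the convexity of $y\mapsto y^m$,
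\begin{equation}\label{eq:jensen}
\text{every $\nu\in\calS_\tau^+$ satisfies $\nu^m\preceq(1+\e)^m|\nu|^mQ$ for some $Q\in\calQ_\tau$.}
\end{equation}

For $\lambda\in T^{s+1}$, let $\calB_\lambda$ be the set of measures $B$ on $V^m$ with $|B|\leq1$ for which there are measures $B_j\leq B$ and $Q_j\in\calQ_{\lambda_j}$, $j\in[s]$, such that
\begin{equation}\label{eq:B}
\frac1s\sum_{j=1}^sB_j\geq(1-4m\e)B\qquad\text{and}\qquad B_j\preceq(1+\e)^mQ_j\quad\text{for all }j\in[s].
\end{equation}
This set is compact and convex, and it contains $0$.

Take $U$, $W$ and $\pi_W$ as in Lemmas~\ref{lem:stable} and~\ref{lem:list}. The lists with $\Prob(W)\geq e^{-r\ell}/2$ have total probability at least $1/2$. From now on, we condition $W$ to be one of them, keeping the measures $\pi_W$ unchanged. By \eqref{eq:posterior}, $\pi_W\leq e^{D_1}\rho$, so $\pi_W$ is $D$-flat. By Lemma~\ref{lem:list}, every fixed $G\subset U$ satisfies
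\begin{equation}\label{eq:bad}
\E\,\pi_W(\Bad(G,W))\leq2e^{-\e^2r/3}.
\end{equation}
Choose $J\in[r]^s$ uniformly and independently of $W$, and consider the random label
\[
\lambda=(\lab(\pi_W),W_{J_1},\dots,W_{J_s}).
\]
For $i\in I$, define
\[
\overline M_{\lambda,i}=\E[M_i(\pi_W)\mid\lambda],\qquad
\delta_i(\lambda)=\min_{B\in\calB_\lambda}\Delta\bigl(\overline M_{\lambda,i},(1+\e)B\bigr).
\]

\smallskip
\emph{Step 2: we have $\E\,\delta_i(\lambda)\leq4\eta$ for every $i\in I$.}
Fix $i$. For each possible value of $\lambda$, \eqref{eq:minimax} gives a test $\kappa_\lambda$ such that
\begin{equation}\label{eq:witness}
\delta_i(\lambda)\leq\bigl\langle\kappa_\lambda,\overline M_{\lambda,i}-(1+\e)B\bigr\rangle\qquad\text{for all }B\in\calB_\lambda.
\end{equation}
Let $P_\lambda$ be the law of its random set, and let $P_*$ be the unweighted average of these laws. Then $\kappa_W=\E[\kappa_\lambda\mid W]$ is a test, and its random set has law
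\begin{equation}\label{eq:mild}
P_W=\E[P_\lambda\mid W]\leq e^{(s+1)\ell}P_*.
\end{equation}
Let $a_W=\langle\kappa_W,M_i(\pi_W)\rangle$, and note that $\E\,a_W=\E\langle\kappa_\lambda,\overline M_{\lambda,i}\rangle$.

Suppose first that $a_W\geq\eta$. Let $G=U\cap F_1\cap\dots\cap F_t$, where $F_1,\dots,F_t$ are drawn from $P_W$ independently of each other and of $J$. We write $\E_G$ for the expectation over these sets alone. Put
\[
Z_W=\int\kappa_W^t\,d\pi_W^m=\E_G\,\pi_W(G)^m,\qquad
S_W=\frac{\kappa_W^t\,\pi_W^m}{Z_W}=\frac{\E_G(1_G\pi_W)^m}{Z_W}.
\]
Since $|M_i(\pi_W)|\leq1$ and $M_i(\pi_W)\leq e^D\pi_W^m$, H\"older's inequality gives $a_W^t\leq e^DZ_W$. As $e^{D/t}\leq1+\e$, we get $Z_W\geq(\eta/2)^t$ and
\[
\langle\kappa_W,S_W\rangle=\frac1{Z_W}\int\kappa_W^{t+1}\,d\pi_W^m\geq Z_W^{1/t}\geq\frac{a_W}{1+\e}.
\]

Next, abbreviate $v_j=v_{G,W,J_j}$, and let
\[
G'=\Bigl\{x\in G:\frac1s\sum_{j=1}^sv_j(x)\geq1-4\e\Bigr\},\qquad
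B_{W,J}=\frac{\E_G(1_{G'}\pi_W)^m}{Z_W}.
\]
We claim that $B_{W,J}\in\calB_\lambda$. Its mass is at most $1$, because $B_{W,J}\leq S_W$. To verify \eqref{eq:B}, take $B_j=\E_G(1_{G'}v_j\pi_W)^m/Z_W$. For $x_1,\dots,x_m\in G'$, we have
\[
\frac1s\sum_{j=1}^s\prod_{u=1}^mv_j(x_u)\geq1-\sum_{u=1}^m\frac1s\sum_{j=1}^s(1-v_j(x_u))\geq1-4m\e,
\]
which gives the first condition. Moreover, $1_Gv_j\pi_W\in\calS^+_{\lambda_j}$, so \eqref{eq:jensen} provides $Q_{G,j}\in\calQ_{\lambda_j}$ with
\[
(1_{G'}v_j\pi_W)^m\preceq(1+\e)^m\pi_W(G)^mQ_{G,j}.
\]
The second condition thus holds with the convex combination $Q_j=\E_G[\pi_W(G)^mQ_{G,j}]/Z_W$. This proves the claim.

If $a_W<\eta$, we set $S_W=B_{W,J}=0$. In both cases, $B_{W,J}\in\calB_\lambda$ and
\begin{equation}\label{eq:sift}
a_W\leq(1+\e)\langle\kappa_W,S_W\rangle+\eta.
\end{equation}

We now bound the mass of $S_W-B_{W,J}$. If $a_W\geq\eta$, then
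\[
|S_W-B_{W,J}|\leq\frac m{Z_W}\,\E_G\bigl[\pi_W(G)^{m-1}\pi_W(G\setminus G')\bigr].
\]
For fixed $W$, $G$ and $x\in G\setminus\Bad(G,W)$, Hoeffding's inequality shows that the probability over $J$ that $x\notin G'$ is at most $e^{-2\e^2s}\leq\eta/m$. Hence, for every $W$,
\[
\E_J|S_W-B_{W,J}|\leq\eta+m(2/\eta)^t\,\E_G\,\pi_W(\Bad(G,W)).
\]
By \eqref{eq:mild}, we may draw $F_1,\dots,F_t$ from $P_*$ in the last expectation at the cost of a factor $e^{(s+1)\ell t}$. The set $G$ is then independent of $W$, so \eqref{eq:bad} applies. Together with \eqref{eq:r}, this gives
\[
\E|S_W-B_{W,J}|\leq2\eta.
\]
Since $S_W$ does not depend on $J$, we have $\E\langle\kappa_\lambda,S_W\rangle=\E\langle\kappa_W,S_W\rangle$. Using \eqref{eq:witness} with $B=B_{W,J}$ and then \eqref{eq:sift}, we conclude that
\[
\E\,\delta_i(\lambda)\leq\E\,a_W-(1+\e)\bigl(\E\langle\kappa_W,S_W\rangle-2\eta\bigr)\leq4\eta.
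\]

\smallskip
\emph{Step 3: the new scheme.}
By Step 2 and because $\theta\leq1$, there is a possible value of $\lambda$ with
\begin{equation}\label{eq:choice}
\sum_{i,i'\in I}\gamma_{ii'}\delta_i(\lambda)\leq4\eta.
\end{equation}
We fix this value and define $\lab^*(\rho)=\lambda$ and $\mu^*(\rho)=\E[\mu(\pi_W)\mid\lambda]$. The latter is a probability measure supported in $\Omega$.

For each $i\in I$, choose $B^{(i)}\in\calB_\lambda$ attaining $\delta_i(\lambda)$, along with measures $B^{(i)}_j$ and $Q^{(i)}_j$ as in \eqref{eq:B}. Write $Q^{(i)}_j=\sum_{X\in\calX_{\lambda_j}}c_{i,j,X}\,\mu(\rho_X)^m$ with non-negative coefficients of sum at most $1$. The new index set is $I\times[s]\times I$, and we put
\[
M^*_{(i,j,u)}(\rho)=\sum_{X\in\calX_{\lambda_j}}c_{i,j,X}\,M_u(\rho_X),\qquad
\gamma^*_{(i,j,u),(i',j',u')}=\frac{\Theta}{s}\,\gamma_{ii'}\gamma_{uu'}1_{j=j'}.
\]
These measures have mass at most $1$ and are bounded by $e^{D+mD_1}\rho^m=e^{D^*}\rho^m$. The matrix $\gamma^*$ is symmetric, does not depend on $\rho$, and has sum at most $\Theta\theta^2$.

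\smallskip
\emph{Step 4: verification of \eqref{eq:scheme}.}
Suppose that $\lab^*(\rho)=\lab^*(\widetilde\rho)=\lambda$, and mark the objects that belong to $\widetilde\rho$ with a tilde. Let $\Phi_0=\Phi(\mu^*(\rho)^m,\mu^*(\widetilde\rho)^m)$.

By Jensen's inequality, $\mu^*(\rho)^m\preceq\E[\mu(\pi_W)^m\mid\lambda]$, and likewise for $\widetilde\rho$. Every measure $\pi_W$ that occurs in either conditional expectation has label $\lambda_0$. So Lemma~\ref{lem:form}(i) and a first application of \eqref{eq:scheme} give
\begin{align*}
\Phi_0&\leq\sum_{i,i'}\gamma_{ii'}\,\Phi\Bigl(\overline M_{\lambda,i},\widetilde{\overline M}_{\lambda,i'}\Bigr)\\
&\leq\sum_{i,i'}\gamma_{ii'}\Bigl((1+\e)^2\,\Phi\bigl(B^{(i)},\widetilde B^{(i')}\bigr)+\delta_i(\lambda)+2\widetilde\delta_{i'}(\lambda)\Bigr).
\end{align*}
By \eqref{eq:choice} and the symmetry of $\gamma$, the error terms sum to at most $12\eta=\e\omega\leq\e\Phi_0$.

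Since $yy'\geq y+y'-1$ for $y,y'\in[0,1]$, the first condition in \eqref{eq:B} implies that
\[
\frac1s\sum_{j=1}^sB^{(i)}_j(a)\,\widetilde B^{(i')}_j(b)\geq(1-8m\e)\,B^{(i)}(a)\,\widetilde B^{(i')}(b)
\]
for all $a,b\in V^m$. Summing over the joined pairs and using the second condition in \eqref{eq:B}, we get
\[
\Phi\bigl(B^{(i)},\widetilde B^{(i')}\bigr)\leq\frac{(1+\e)^{2m}}{(1-8m\e)s}\sum_{j=1}^s\Phi\bigl(Q^{(i)}_j,\widetilde Q^{(i')}_j\bigr).
\]
The measures $Q^{(i)}_j$ and $\widetilde Q^{(i')}_j$ are built from conditional measures that all have label $\lambda_j$. By bilinearity, a second application of \eqref{eq:scheme} gives
\[
\Phi\bigl(Q^{(i)}_j,\widetilde Q^{(i')}_j\bigr)\leq\sum_{u,u'}\gamma_{uu'}\,\Phi\bigl(M^*_{(i,j,u)}(\rho),M^*_{(i',j,u')}(\widetilde\rho)\bigr).
\]
Combining these inequalities yields \eqref{eq:scheme} for the new scheme.
\end{proof}

\section{The general case}\label{sec:general}

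We first bound $R_d(k)$ by squaring the gain $O(\log\log k)$ times.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
By enlarging $C_d$, we may assume that $k$ is large in terms of $d$. As $R_1(k)=2$, it suffices to show that for every $d\geq1$,
\begin{equation}\label{eq:recursion}
\log R_{d+1}(k)\leq\exp\bigl(O_d((\log\log k)^3)\bigr)\log R_d(k).
\end{equation}
Consider a coloring with $k$ colors and no $(d+1)$-cube on a vertex set $V$. Proposition~\ref{prop:base} provides a $(\theta_0,\ell_0,D_0)$-scheme with $\ell_0=d\log k$. Choose $\e_0=\e_0(d)>0$ such that $\vartheta=(1+\e_0)\theta_0<1$. After $i$ applications of Proposition~\ref{prop:square}, we have a $(\theta_i,\ell_i,D_i)$-scheme with
\[
(1+\e_0)\theta_i=\vartheta^{2^i},\qquad\ell_i=(C_0\log k)^i\ell_0,\qquad D_i\leq(C_0\ell_i^4)^iD_0.
\]
Since $\log(1/\omega)=O_d(\log k)$, there is $i=\log_2\log k+O_d(1)$ with $\theta_i<\omega$. For this $i$, we have $\log\ell_i=O_d((\log\log k)^2)$, and hence
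\[
D_i\leq\exp\bigl(O_d((\log\log k)^3)\bigr)\log R_d(k).
\]
Lemma~\ref{lem:end} gives $|V|<e^{D_i}$, which proves \eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:EG}]
Label the vertices with distinct binary strings of length $\lceil\log_2n\rceil$, and color each edge by the first position in which its ends differ. A set that spans $j$ colors has at most $2^j$ vertices. Thus every $K_p$ receives at least $d=\lceil\log_2p\rceil$ colors, which proves the first assertion.

A $d$-cube has at least $p$ vertices and spans at most $d$ colors. If $q>d$, then $k=f(n,p,q)$ therefore satisfies $n<R_d(k)$. For large $n$, Theorem~\ref{thm:cube} gives $\log\log n<C_d(\log\log k)^3$, as required.
\end{proof}

To pass from $K_4$ to arbitrary graphs, we follow Versteegen's reduction \cite{Versteegen}, which uses dependent random choice \cite{FSdrc}. A crude form is enough for us, and we include its proof. Let $N_H(k)$ be the least $n$ such that every edge coloring of $K_n$ with $k$ colors has an even-chromatic copy of $H$.

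\begin{lemma}\label{lem:reduction}
If $H$ has an even number of edges and $k\geq3$, then $N_H(k)\leq(kR_2(k))^{O_H(1)}$.
\end{lemma}

\begin{proof}
We use induction on the number of vertices. The claim is trivial if $H$ has at most one vertex, and it holds for $K_4$ because a $2$-cube is even-chromatic.

For any other $H$, there is a non-empty set $A\subsetneq V(H)$ with $|A|\leq4$ such that the number of edges inside $A$ and the number of edges leaving $A$ are both even. Indeed, we may take a vertex of even degree or, if there is none, two non-adjacent vertices. If neither exists, then $H$ is a clique whose order is a multiple of $4$ and at least $8$, and we take any four vertices. In each case, $H-A$ also has an even number of edges.

Let $N=\max\{N_{H[A]}(k),N_{H-A}(k),4\}$ and $n=(2k)^8(N+1)^2$. It suffices to show that $N_H(k)\leq n$. In an edge coloring of $K_n$ with $k$ colors, some color class has average degree at least $n/(2k)$. In this graph, take the common neighborhood of eight independent uniformly random vertices. Its expected size is at least $n(2k)^{-8}\geq N+1$. The expected number of its $4$-subsets with fewer than $N$ common neighbors is at most $n^4(N/n)^8\leq1$. Deleting a vertex from each such subset, we find a set of at least $N$ vertices, any four of which have at least $N$ common neighbors.

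Choose an even-chromatic copy of $H[A]$ in this set, and an even-chromatic copy of $H-A$ in the common neighborhood of the first copy. The edges of $H$ between the two copies have the same color and are even in number, so we obtain an even-chromatic copy of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $H$ has an edge. Let $k=r_H(n)$. Then $n<N_H(k)$, so $k\to\infty$ as $n\to\infty$. By Lemma~\ref{lem:reduction} and Theorem~\ref{thm:cube},
\[
\log\log n\leq\log\log(kR_2(k))+O_H(1)\leq(C_2+1)(\log\log k)^3
\]
for large $n$. This is the claimed bound on $r_H(n)$ with $c=(C_2+1)^{-1/3}$. The bound on $\dlin_H(n)$ follows from \eqref{eq:code-color}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Both $r_{K_4}(n)$ and $f(n,4,3)$ are now known to lie between
\[
\exp\bigl(\exp\bigl(c(\log\log n)^{1/3}\bigr)\bigr)\qquad\text{and}\qquad\exp\bigl(O(\sqrt{\log n})\bigr).
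\]
This supports Versteegen's expectation \cite{Versteegen} that the logarithmic bound is far from the truth, but it does not give a lower bound of the same shape as the constructions.

\begin{question}\label{q:quasi}
Is $R_2(k)\leq\exp((\log k)^{O(1)})$?
\end{question}

By Lemma~\ref{lem:reduction}, a positive answer would give $\dlin_H(n)\leq\exp(-(\log n)^c)$ for all $H$ with an even number of edges and all large $n$. Our loss relative to this bound comes entirely from Proposition~\ref{prop:square}, which multiplies $\ell$ by $O(\log k)$ and $D$ by $O(\ell^4)$. If both factors could be made constant, then the proof of Theorem~\ref{thm:cube} would answer Question~\ref{q:quasi}.

Finally, our results concern linear codes only, since \eqref{eq:code-color} depends on linearity. They do not settle Alon's question \cite{Alon} of whether every family of graphs on $[n]$ in which no two members differ by a copy of $K_4$ has density $o(1)$.

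\end{document}
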